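\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{definition}{Definition}

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\fin}{\mathrm{in}}
\newcommand{\fout}{\mathrm{out}}
\newcommand{\Prox}{\mathrm{Prox}}
\newcommand{\Br}{\mathcal{D}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Dom}{\mathcal{Z}}
\newcommand{\tO}{\tilde{O}}

\title{Round- and Message-Optimal Broadcast\\ via Expander Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
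\maketitle

\begin{abstract}
We give a \CONGEST algorithm that broadcasts $k$ tokens, placed arbitrarily in an
unknown network, in $\tO(\OPT)$ rounds and with $\tO(m+nk)$ messages. Here $\OPT$
is the running time of the fastest protocol tailored to the given network and
placement. Up to polylogarithmic factors, this settles the problem of universally
optimal broadcast raised by Ghaffari (ICALP 2015). Such a round bound was
previously known after $\tO(D+k)$ rounds of preprocessing, for $k=\Omega(n)$, and
on expanders.

The algorithm follows the framework of Chang, Pettie, and Zhang, which splits a
network into expanders of large minimum degree, a part of low arboricity, and a
remainder that is treated recursively. It has three components.
\begin{itemize}
\item For any $W$, we thin the network to $\tO(nW)$ edges in $\tO(1)$ rounds,
while preserving the length and congestion of every flow of rate at most $W$.
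\item If packets can be routed to a set of vertices with length and congestion
$h$, we find and execute such a routing in $\tO(h)$ rounds.
\item We reduce broadcast to $O(\log n)$ routing problems of this kind.
\end{itemize}
The same bounds hold for summing vectors of length $k$ over all vertices.
\end{abstract}

\section{Introduction}

This paper is about the task of making $k$ pieces of data known to every vertex
of a distributed network. With unlimited bandwidth, flooding does the job within
$D$ rounds, where $D$ is the diameter. When an edge carries only one piece per
round, the textbook solution~\cite{Topkis85,Peleg00} pipelines everything through
one BFS tree and takes $O(D+k)$ rounds. This cannot be improved on a path. On a
richer network, however, a single tree leaves almost all of the bandwidth idle,
and the best running time depends on the topology in a more delicate way.

\paragraph{The \CONGEST Model.}
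The network is a connected simple graph $G=(V,E)$ with $n\ge 2$ vertices and $m$
edges. Time is divided into synchronous rounds, and in one round an edge can carry
a message of $O(\log n)$ bits in each direction. A vertex starts out knowing $n$,
its own unique $O(\log n)$-bit identifier, and its incident ports. It has private
random bits, and local computation is free. We count both rounds and messages.
The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$, and \emph{w.h.p.}
means with probability $1-n^{-c}$ for a constant $c$ of our choice.

\paragraph{Multi-Message Broadcast.}
A \emph{token} is a word of $\kappa=\Theta(\log n)$ bits. We study two problems,
in both of which $1\le k\le n^{O(1)}$.
\begin{description}
\item[Broadcast.] Each vertex $u$ holds a list of $k_u\ge 0$ tokens, and
$k=\sum_u k_u$. Every vertex must learn every list, along with its owner.
\item[Aggregation.] Each vertex holds a vector of $k$ integers modulo $2^\kappa$.
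Every vertex must learn the sum of all the vectors.
\end{description}
For Broadcast, let $\OPT$ be the least $T$ such that some $T$-round protocol,
designed for this particular graph $G$ and these particular numbers $k_u$,
succeeds with probability at least $2/3$ whatever the tokens are. The protocol may
use shared randomness and network coding. An algorithm is \emph{universally
optimal}~\cite{GKP98,HWZ21} if it takes $\tO(\OPT)$ rounds on every instance
without being told the graph.

\paragraph{Universally Optimal Broadcast.}
Ghaffari~\cite{Ghaffari15} asked for such an algorithm. He showed how to build a
broadcast schedule of nearly optimal length, but the construction takes
$\tO(D+k)$ rounds, as long as the textbook broadcast itself. Chandra, Chang, Dory,
Ghaffari, and Leitersdorf~\cite{CCDGL24} gave an algorithm with
$O((n+k)\log n/\lambda)$ rounds, where $\lambda$ is the edge connectivity. This is
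universally optimal when $k=\Omega(n)$. Paramonov and Wattenhofer~\cite{PW25} came
within a polylogarithmic factor of the optimum on every expander. Very recently,
Emdin, Guerraoui, and Paramonov~\cite{EGP26} characterized the completion time of
broadcast when the topology is known in advance. They point out that their
parameter is the benchmark for a universally optimal \CONGEST algorithm, and that
no distributed way of computing it is known.

These algorithms can be far from optimal. Take a balanced binary tree on
$\sqrt n$ nodes, replace each node by a clique of size $\sqrt n$ and each edge by
a perfect matching, and put $k=\sqrt n$ tokens on one vertex. Each token can
travel through its own copy of the tree, so $\OPT=O(\log n)$. Yet $D+k$ and
$n/\lambda$ are both $\Omega(\sqrt n)$, and the conductance is $O(1/n)$.

\paragraph{From Expanders to General Graphs.}
Chang, Pettie, and Zhang~\cite{CPZ19} introduced a general way to carry a
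\CONGEST algorithm from expanders to arbitrary networks, and applied it to
triangle enumeration. They split the edges into three sets. The components of
$E_m$ have high conductance and large minimum degree, and are handled by
techniques for expanders. The set $E_s$ has low arboricity, and is given to an
algorithm that is cheap on sparse graphs. The set $E_r$ holds a constant fraction
of the edges and is handled by recursion. We apply this plan to broadcast.

\paragraph{Our Results.}
We show that Broadcast can be solved, w.h.p., in $O(\OPT\cdot\log^8 n)$ rounds
and with $\tO(m+nk)$ messages on every network (Theorem~\ref{th:broadcast}). The
vertices also learn $\OPT$ up to a polylogarithmic factor. The same holds for
Aggregation (Corollary~\ref{cor:aggregate}).

The message bound is optimal up to polylogarithmic factors as well. In an
execution of polynomial length, a message tells its receiver only $O(\log n)$
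bits, its port and timing included, so $\Omega(nk)$ messages are needed on every
network. In the worst case $\Omega(m)$ messages are needed even for one
token~\cite{KPPRT15}.

\subsection{Technical Overview}

For a vertex set $X$, let $\vol(X)$ be the sum of its degrees and $\partial(X)$
the set of edges with exactly one endpoint in $X$. A graph has \emph{conductance}
at least $\phi$ if $|\partial(X)|\ge\phi\min\{\vol(X),\vol(\bar X)\}$ for all $X$.
All of our arguments are phrased in terms of the following notion.

\begin{definition}
A \emph{routing} is a finite collection of walks with nonnegative weights. It
\emph{sends} $x$ units from $u$ to a set $S$ if its walks from $u$ to vertices of
$S$ have total weight $x$. The \emph{load} of an edge is the total weight of the
walks through it, counted with multiplicity. The routing has \emph{quality $h$} if
every walk has at most $h$ edges and every edge has load at most $h$.
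\end{definition}

Let $Q$ be the least integer $h\ge1$ such that, for each vertex $v$ separately,
some routing of quality $h$ sends $k_u$ units from every $u$ to $v$. A standard
cut argument gives $Q=O(\OPT)$, so our target is $\tO(Q)$ rounds. Suppose that we
have guessed $h\approx Q$. The tokens must then move at a rate of about $W=k/h$
per round.

\paragraph{The Dense Part.}
An expander of minimum degree well above $W$ has more edges than we can use. If
its edges are colored at random with $W$ colors, each color spans it with
polylogarithmic diameter, so $W$ shallow trees can stand in for the whole
expander. By the tripartition of~\cite{CPZ19} and recursion on $E_r$, all but
$\tO(nW)$ edges of any graph lie in such expanders. We never compute the
tripartition. A local test lets each edge decide whether it can be dropped, and
the tripartition proves that few edges stay.

\paragraph{The Sparse Part.}
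On the remaining graph $H$ we can afford to use every edge in every round, because
$\tO(nW)\cdot\tO(h)=\tO(nk)$. We use this freedom to compute flows. The main
subroutine routes packets to a set $S$ when it does not matter which vertex of $S$
a packet reaches. Any fixed polynomial dependence on $h$ other than a nearly
linear one would lose universal optimality. We get $\tO(h)$ rounds from an
accelerated first-order method based on Sherman's regularizer~\cite{Sherman17},
arranged so that no step needs global communication.

\paragraph{From Routing to Broadcast.}
We gather the tokens at a leader $s$ and draw random sets
$V=X_0\supseteq X_1\supseteq\cdots$, each about half of the previous one. Once
$X_{i+1}\cup\{s\}$ knows all tokens, every vertex of $X_i$ sends $k$ requests, one
per token, to that set. Any informed vertex can answer any request, so this is a
routing problem of the kind just described. We show that it has a solution of
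quality $\tO(Q)$, however large $X_i$ is.

The tripartition is what makes the two bounds compatible. If the last two steps
are run on $G$ itself, they take $O(\OPT\cdot\log^5 n)$ rounds, but we can only
bound their messages by $\tO(m\cdot\OPT)$.

\subsection{Additional Related Works}

Censor-Hillel, Ghaffari, and Kuhn~\cite{CGK14} computed packings of spanning trees
with nearly optimal throughput, with no bound on depth. Chuzhoy, Parter, and
Tan~\cite{CPT20} showed that many short disjoint paths between all pairs yield a
packing of shallow trees. Our Lemma~\ref{le:halving} is an existence statement of
the same type, and its proof uses the ball-packing argument familiar from
bounded-diameter network design~\cite{MRSRRH98,CPT20}. Lemma~\ref{le:lower} is the
cut-set bound~\cite{ACLY00} in a time-expanded network. We include both proofs
and claim no novelty for the characterization of $\OPT$, for which
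see~\cite{EGP26}. Our contribution is the algorithm.

Haeupler, Hershkowitz, and Saranurak~\cite{HHS23} approximate flows along paths of
length at most $h$ to high accuracy, in a number of rounds that is a large
polynomial in $h$. Hop-constrained expander decompositions~\cite{HRG22} give
algorithms for several other problems whose running time is polynomial in the
optimum, times $n^{o(1)}$. The optimization method of Section~\ref{se:route} is
mirror prox~\cite{Nemirovski04} with the regularizer of~\cite{Sherman17}, analyzed
in the manner of Cohen, Sidford, and Tian~\cite{CST21}. Related methods have been
used for optimal transport and for streaming matching~\cite{JST19,AJJST22}. Those
versions normalize a vector in each step, which would cost $\Theta(D)$ rounds
here.

Random edge colorings were used for broadcast in~\cite{CCDGL24}. Expanders of
large minimum degree were used to build fault-tolerant spanners by Bodwin,
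Haeupler, and Parter~\cite{BHP24}.

\subsection{Organization}

Section~\ref{se:sparsify} shows how to thin the network, and
Section~\ref{se:route} how to route packets to a set. Section~\ref{se:broadcast}
combines the two into algorithms for Broadcast and Aggregation.
Section~\ref{se:conclusion} states what remains open.

\section{Algorithm for Graph Sparsification}\label{se:sparsify}

This section establishes the following theorem. Logarithms are to base 2.

\begin{theorem}\label{th:sparsify}
There is a value $\gamma=O(\log^3 n)$ with the following property. Given an
integer $1\le W\le n^{O(1)}$, we can compute a connected spanning subgraph $H$ of
$G$ in $O(\log^4 n)$ rounds and with $\tO(m)$ messages such that, w.h.p.,
\begin{itemize}
\item[(a)] $H$ has $O(nW\log^3 n)$ edges, and
\item[(b)] for every $h\ge 1$ and every routing in $G$ of quality $h$ and total
weight at most $Wh$, there is a routing in $H$ of quality $\gamma h$ that sends
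the same amount between each pair of vertices.
\end{itemize}
\end{theorem}

\subsection{Subroutines}

We need three lemmas. The first is the existential form of the tripartition
of~\cite{CPZ19}. The second says that its expanders survive sampling, and the
third is a standard clustering routine. Throughout, $\phi=1/(8\log n)$.

\begin{lemma}[Tripartition~\cite{CPZ19}]\label{le:tripartition}
Let $E'\subseteq E$ and $d\ge1$. There is a partition $E'=E_m\cup E_s\cup E_r$
such that every component induced by $E_m$ has minimum degree at least $d$ and
conductance at least $\phi$, $|E_s|\le nd$, and $|E_r|\le|E'|/2$.
\end{lemma}

\begin{proof}
Start with $E_m=E'$, and apply the following two operations for as long as
possible. Degrees and volumes refer to the current $E_m$.
\begin{itemize}
\item If a vertex has positive degree less than $d$, move its edges to $E_s$.
\item If a component has a cut $(X,\bar X)$ with $\vol(X)\le\vol(\bar X)$ and
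$|\partial(X)|<\phi\vol(X)$, move $\partial(X)$ to $E_r$.
\end{itemize}
At the end $E_m$ is as required. The first operation is applied to each vertex at
most once, so $|E_s|\le nd$. Pay for the second by charging $\phi$ to each pair
(edge, endpoint) whose endpoint is in $X$. Whenever a pair is charged, the volume
of the component containing its endpoint drops by at least half. Volumes start
below $n^2$, so no pair is charged more than $2\log n$ times. Hence
$|E_r|\le 2|E'|\cdot\phi\cdot2\log n=|E'|/2$.
\end{proof}

\begin{lemma}[Sampling]\label{le:sampling}
There are $d=O(W\log^2 n)$ and $r=O(\log^2 n)$ for which the following holds. Let
$J$ be a graph on at most $n$ vertices with minimum degree at least $d$ and
conductance at least $\phi$. If each edge is kept independently with probability
$1/W$, then w.h.p.\ the kept edges span $J$ with diameter at most $r$.
\end{lemma}

\begin{proof}
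We use Karger's theorem~\cite{Karger99}: for a large enough constant $c$, if a
graph on at most $n$ vertices has minimum cut at least $c\log n/p$ and its edges
are kept independently with probability $p$, then w.h.p.\ the size of every cut is
between $1/2$ and $3/2$ times its expectation. Every cut of $J$ has at least
$\phi d$ edges, so the theorem applies with $d=cW\log n/\phi$. Degrees are sizes
of cuts too, so the sample has no isolated vertex and has conductance at least
$\phi/3$. In the sample, a ball holding at most half of the volume therefore grows
in volume by a factor $1+\phi/3$ when its radius grows by one. Balls of radius
$O(\log n/\phi)$ thus hold more than half of the volume, and any two of them meet.
\end{proof}

\begin{lemma}[Clustering~\cite{MPX13}]\label{le:cover}
Given $r\ge1$ and a spanning subgraph $J$ of $G$, we can compute a family of
rooted trees in $J$, each of depth $O(r\log n)$, such that every vertex lies in
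$O(\log n)$ trees and, w.h.p., any two vertices at distance at most $r$ in $J$ lie
in a common tree. Each vertex learns the identifiers of its trees and its incident
tree edges. The algorithm takes $O(r\log^2 n)$ rounds and sends $O(\log n)$
messages over each edge of $J$ and none over other edges.
\end{lemma}

The family consists of $O(\log n)$ independent runs of the random-shift clustering
of Miller, Peng, and Xu with parameter $1/r$. One run is a single BFS with delayed
starts, and it leaves any given ball of radius $r$ uncut with constant
probability.

\subsection{Proof of Theorem~\ref{th:sparsify}}

\paragraph{Algorithm.}
Take $d$ and $r$ from Lemma~\ref{le:sampling}.
\begin{enumerate}
\item Each edge receives an independent uniformly random color from
$\{1,\dots,W\}$, drawn by its endpoint with the smaller identifier. Let $G_j$ be
the spanning subgraph formed by the edges of color $j$.
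\item Apply Lemma~\ref{le:cover} to $G_1,\dots,G_W$ in parallel. Call color $j$
\emph{good} for an edge $\{u,v\}\in E$, of any color, if $u$ and $v$ lie in a
common tree of $G_j$.
\item Each edge draws $\Theta(\log n)$ colors independently and uniformly. Its
endpoints exchange the identifiers of their trees in these colors. The edge
\emph{passes} if all of these colors are good for it.
\item Let $H$ consist of all tree edges and all edges that do not pass.
\end{enumerate}

\paragraph{Analysis.}
The graphs $G_j$ are edge-disjoint, so Step 2 takes $O(\log^4 n)$ rounds and
$O(m\log n)$ messages. Step 3 sends $O(\log^2 n)$ messages over each edge. The
endpoints of a dropped edge share a tree, so $H$ is connected. It remains to check
(a) and (b).

\begin{claim}
Property (a) holds w.h.p.
\end{claim}

\begin{proof}
Apply Lemma~\ref{le:tripartition} to $E$, then to the resulting $E_r$, and so on.
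After $O(\log n)$ levels nothing is left. The sets $E_s$ of all levels contain
$O(nd\log n)=O(nW\log^3 n)$ edges in total. Every other edge belongs to a
component $J$ of one of the sets $E_m$. These components do not depend on the
colors, and there are at most $m$ of them. By Lemma~\ref{le:sampling} and a union
bound, w.h.p.\ for every $J$ and every color $j$, any two vertices of $J$ are at
distance at most $r$ in $G_j$. By Lemma~\ref{le:cover}, w.h.p.\ every color is
then good for every edge of $J$, and all these edges pass. Finally, each color
contributes $O(n\log n)$ tree edges.
\end{proof}

\begin{claim}
Property (b) holds w.h.p.
\end{claim}

\begin{proof}
An edge for which fewer than half of the colors are good passes with polynomially
small probability. So w.h.p.\ at least half of the colors are good for each
dropped edge. We assume this, and no other random event is needed.

Let $q=\lceil2\log n\rceil$. Call a $q$-tuple of colors \emph{complete} if it
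contains a good color for every dropped edge. A uniformly random tuple fails to be
complete with probability at most $m2^{-q}\le1/2$. Consequently, a uniformly
random \emph{complete} tuple contains any given color with probability at most
$2q/W$.

Let $P$ be a walk of the given routing, and fix a complete tuple. Replace each
dropped edge of $P$ by the path between its endpoints in a tree whose color is in
the tuple, and then erase loops. The result is a simple path in $H$ with the same
endpoints as $P$ and with $O(hr\log n)=O(h\log^3n)$ edges. Each of its edges
either lies on $P$ or has a color in the tuple. Divide the weight of $P$ equally
among the paths obtained from all complete tuples. Since the total weight is at
most $Wh$, the new load of an edge is at most
\[
h+Wh\cdot\frac{2q}{W}=O(h\log n).\qedhere
\]
\end{proof}

\section{Algorithm for Routing to a Set}\label{se:route}

In this section $H$ is a connected spanning subgraph of $G$, and all communication
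takes place in $H$. We are given a nonempty set $S\subseteq V$, and each vertex
knows whether it belongs to $S$. Each vertex $v\notin S$ holds $b_v$ packets of
$O(\log n)$ bits, and $b_v=0$ for $v\in S$. All vertices know an integer $h\ge 1$.
Both $h$ and $\|b\|_1=\sum_v b_v$ are at most $n^{O(1)}$. We call the instance
\emph{feasible} if some routing in $H$ of quality $h$ sends $b_v$ units from each
$v$ to $S$.

\begin{theorem}\label{th:route}
There is an algorithm that always stops after $O(h\log^3 n)$ rounds and has the
following guarantee on feasible instances. W.h.p., every packet reaches some
vertex of $S$, and an $O(\log n)$-bit reply chosen by that vertex returns to the
origin of the packet.
\end{theorem}

The algorithm makes repeated calls to a black box that computes a fractional flow.

\paragraph{Specification of the Black Box.}
Let $A$ contain both orientations of every edge of $H$, so that $|A|\le n^2$. For
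$f\in[0,h]^A$, let $\fin_f(v)$ and $\fout_f(v)$ be the sums of $f$ over the arcs
entering and leaving $v$. Define
\[
\ex_f(v)=b_v+\fin_f(v)-\fout_f(v),\qquad
\Psi(f)=\sum_{v\notin S}\max\{\ex_f(v),0\}+\frac{\|f\|_1}{10h}.
\]
The first term of $\Psi$ measures the flow that gets stuck, and the second
penalizes long walks.

\begin{lemma}\label{le:flow}
In $O(h\log^2 n)$ rounds we can deterministically compute $f\in(0,h]^A$, with each
$f_a$ known to both endpoints of $a$. If the instance is feasible and
$\|b\|_1\ge1$, then $\Psi(f)\le\|b\|_1/4$.
\end{lemma}

We first derive the theorem from this lemma.

\begin{proof}[Proof of Theorem~\ref{th:route}]
The algorithm makes $\Theta(\log n)$ attempts. In each attempt $b$ counts the
packets that have not yet received a reply. Removing packets preserves
feasibility. An attempt begins by computing $f$ with Lemma~\ref{le:flow}. Put
$M_v=\max\{\fout_f(v),\,b_v+\fin_f(v)\}$.

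Each packet now performs an independent random walk. At a vertex $v\notin S$ it
takes each outgoing arc $a$ with probability $f_a/M_v$. With the remaining
probability, which equals $\max\{\ex_f(v),0\}/M_v$, it is discarded. It stops on
reaching $S$, and is discarded if it has not done so after $10h$ steps.

\paragraph{Success of an Attempt.}
Let $x_v^t$ be the expected number of visits to $v\notin S$ by all packets during
their first $t$ steps, starting positions included. Then $x_v^0=b_v\le M_v$, and
by induction
\[
x_v^{t+1}\le b_v+\sum_{a=(u,v),\ u\notin S}x_u^t\,\frac{f_a}{M_u}
\le b_v+\fin_f(v)\le M_v .
\]
So each arc $a$ is traversed at most $f_a$ times in expectation, and at most
$\max\{\ex_f(v),0\}$ packets are discarded by the random choice at $v$. The
expected total number of steps is at most $\|f\|_1$, so in expectation at most
$\|f\|_1/(10h)$ packets make $10h$ steps. The expected number of failed packets is
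therefore at most $\Psi(f)\le\|b\|_1/4$. After $\Theta(\log n)$ attempts, w.h.p.\
no packet is left.

\paragraph{Scheduling.}
We use random delays~\cite{LMR94}. An attempt has $11h$ slots. Each packet draws
$\delta$ uniformly from $\{0,\dots,h-1\}$ and makes its $i$th step in slot
$\delta+i$. The number of packets that cross an arc $a$ in a given slot is a sum
of independent indicators, with mean at most $f_a/h\le1$. W.h.p.\ it is
$O(\log n)$ for all arcs, slots, and attempts. We let a slot last
$\Theta(\log n)$ rounds and drop any packets that do not fit, which w.h.p.\ never
happens. Vertices record what they forward, and the replies return by running the
slots backwards. With the call to Lemma~\ref{le:flow}, an attempt takes
$O(h\log^2 n)$ rounds.
\end{proof}

\subsection{Distributed Algorithm}

We now prove Lemma~\ref{le:flow}. This subsection describes the iteration and
bounds the number of steps, and Section~\ref{se:implement} carries out one step in
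$O(\log n)$ rounds.

\paragraph{Terminology.}
Let $f_{\min}=1/(100n^2)$. Let $\Dom$ be the set of pairs $z=(f,y)$ with
$f\in[f_{\min},h]^A$, $y\in[0,1]^V$, and $y_v=0$ for $v\in S$. The function
\[
\Lag(f,y)=\sum_v y_v\,\ex_f(v)+\frac{\|f\|_1}{10h}
=\sum_v b_vy_v+\sum_{a=(u,v)}f_a\Big(y_v-y_u+\frac1{10h}\Big)
\]
is affine in each argument, and its maximum over the allowed $y$ is $\Psi(f)$.
Write $g=(\nabla_f\Lag,-\nabla_y\Lag)$. An \emph{incidence} is a pair $(a,v)$ in
which $v$ is an endpoint of the arc $a$. The regularizer is
\[
R(f,y)=\sum_{\text{incidences }(a,v)}\psi(f_a,y_v),\qquad
\psi(x,\theta)=x\theta^2+12\,x\ln x .
\]
Let $\Br(z'\|z)=R(z')-R(z)-\langle\nabla R(z),z'-z\rangle$. For $z\in\Dom$ and a
vector $c$, let $\Prox(z,c)$ be the minimizer over $z'\in\Dom$ of
$\frac14\langle c,z'\rangle+\Br(z'\|z)$. Section~\ref{se:implement} shows that it
is unique. We write $z'\approx z''$ if $z'$ lies in $\Dom$ and differs from $z''$
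by at most $\xi$ in each coordinate, where $\xi=n^{-O(1)}$ is chosen small enough.

\paragraph{The Iteration.}
Start from $z_0=(f_{\min}\mathbf 1,\mathbf 0)$. For $t=0,\dots,T-1$, where
$T=\Theta(h\log n)$, compute
\[
w_t\approx\Prox(z_t,g(z_t)),\qquad z_{t+1}\approx\Prox(z_t,g(w_t)).
\]
Output the average $\bar f$ of the flow parts of $w_0,\dots,w_{T-1}$.

The analysis rests on one inequality. It holds incidence by incidence, which is
why neither degrees nor the size of the graph appear in it.

\begin{lemma}\label{le:threepoint}
For all $z,z',z''\in\Dom$ we have $\Br(z'\|z)\ge0$ and
\[
\langle g(z')-g(z),\,z'-z''\rangle\le4\big(\Br(z'\|z)+\Br(z''\|z')\big).
\]
\end{lemma}

\begin{proof}
Fix an incidence $(a,v)$. Let $(x,\theta)$, $(x',\theta')$, $(x'',\theta'')$ be
the values of $(f_a,y_v)$ in $z,z',z''$, and put
\[
\sigma=\sqrt{x'}-\sqrt x,\quad \delta=\theta'-\theta,\quad
\sigma'=\sqrt{x''}-\sqrt{x'},\quad \delta'=\theta''-\theta'.
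\]
Note that $|\theta|,|\delta|,|\delta'|\le1$, and that
\begin{equation}\label{eq:sqrt}
|x'-x|\le2|\sigma|\sqrt{x'}+\sigma^2,\qquad
|x''-x'|\le2|\sigma'|\sqrt{x'}+\sigma'^2 .
\end{equation}
The contribution of this incidence to $\Br(z'\|z)$ is
\begin{equation}\label{eq:bregman}
\Delta=x'\delta^2+2\theta(x'-x)\delta+12\big(x'\ln(x'/x)-x'+x\big).
\end{equation}
The last bracket is at least $\sigma^2$. Indeed, with $\rho=\sqrt{x'/x}$, their
difference is $2x\rho(\rho\ln\rho-\rho+1)\ge0$. By~\eqref{eq:sqrt}, the middle
term has absolute value at most
$4|\sigma|\sqrt{x'}|\delta|+2\sigma^2\le\frac12x'\delta^2+10\sigma^2$. The same
reasoning applies to the contribution $\Delta'$ to $\Br(z''\|z')$, and so
\[
\Delta\ge\tfrac12x'\delta^2+2\sigma^2,\qquad
\Delta'\ge\tfrac12x''\delta'^2+2\sigma'^2 .
\]
In particular $\Br\ge0$.

The bilinear part of $\Lag$ has one term $\pm f_ay_v$ per incidence. Our incidence
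therefore contributes at most $|x'-x||\delta'|+|x''-x'||\delta|$ to the left side
of the claimed inequality. Using~\eqref{eq:sqrt} and $x'\le2x''+2\sigma'^2$, we
get
\begin{align*}
|x'-x||\delta'|&\le2\sigma^2+x'\delta'^2\le2\sigma^2+2x''\delta'^2+2\sigma'^2,\\
|x''-x'||\delta|&\le2\sigma'^2+x'\delta^2 .
\end{align*}
The two bounds add up to at most $2\Delta+4\Delta'$. Now sum over all incidences.
\end{proof}

\begin{lemma}[Correctness]\label{le:correct}
If the instance is feasible and $\|b\|_1\ge1$, then $\Psi(\bar f)\le\|b\|_1/4$.
\end{lemma}

\begin{proof}
The first-order optimality condition for $\hat z=\Prox(z,c)$ says that for all
$p\in\Dom$,
\begin{equation}\label{eq:prox}
\tfrac14\langle c,\hat z-p\rangle\le\Br(p\|z)-\Br(p\|\hat z)-\Br(\hat z\|z).
\end{equation}
On $\Dom$, the coordinates of $g$ and the first and second derivatives of $R$ are
bounded by $n^{O(1)}$, because $f\ge f_{\min}$. For the vectors $c$ that we use,
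both sides of~\eqref{eq:prox} are thus $n^{O(1)}$-Lipschitz in $\hat z$. We choose
$\xi$ so that~\eqref{eq:prox} holds, with an additive error of at most $1/800$,
for every $\hat z\approx\Prox(z,c)$.

Apply this to $w_t$ with $p=z_{t+1}$, and to $z_{t+1}$ with an arbitrary
$p\in\Dom$. Add the two inequalities to the one from Lemma~\ref{le:threepoint} for
$(z_t,w_t,z_{t+1})$, divided by $4$. The result, multiplied by $4$, is
\[
\langle g(w_t),w_t-p\rangle\le4\big(\Br(p\|z_t)-\Br(p\|z_{t+1})\big)+\tfrac1{100}.
\]
If $w_t=(f_t,y_t)$ and $p=(\tilde f,\tilde y)$, the left side equals
$\Lag(f_t,\tilde y)-\Lag(\tilde f,y_t)$, which is at least
$\Lag(f_t,\tilde y)-\Psi(\tilde f)$. Average over $t$, and choose $\tilde y$ so
that $\Lag(\bar f,\tilde y)=\Psi(\bar f)$. Since $\Br\ge0$,
\begin{equation}\label{eq:final}
\Psi(\bar f)\le\Psi(\tilde f)+\frac{4\,\Br(p\|z_0)}{T}+\frac1{100}.
\end{equation}

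It remains to choose $\tilde f$. Take a routing that witnesses feasibility, and
let $f^*_a$ be the weight it sends across the arc $a$. Then $f^*\in[0,h]^A$,
$\|f^*\|_1\le h\|b\|_1$, and $\ex_{f^*}$ vanishes outside $S$. Hence
$\Psi(f^*)\le\|b\|_1/10$. Let $\tilde f_a=\max\{f^*_a,f_{\min}\}$. As
$\|\tilde f-f^*\|_1\le1/100$, we have
$\Psi(\tilde f)\le\|b\|_1/10+1/50$ and $\|\tilde f\|_1\le2h\|b\|_1$.
By~\eqref{eq:bregman} with $x=f_{\min}$ and $\theta=0$,
\[
\Br(p\|z_0)\le2\sum_a\tilde f_a\big(1+12\ln(h/f_{\min})\big)=O(h\|b\|_1\log n).
\]
For a suitable $T=\Theta(h\log n)$, which does not depend on $b$, the middle term
of~\eqref{eq:final} is at most $\|b\|_1/10$. Altogether
$\Psi(\bar f)\le\|b\|_1/5+3/100\le\|b\|_1/4$.
\end{proof}

\subsection{Implementation}\label{se:implement}

We say that a point $(f,y)$ is \emph{stored} if each $y_v$ is known to $v$ and its
neighbors in $H$, and each $f_a$ is known to both endpoints of $a$.

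\begin{lemma}\label{le:prox}
If $z,z'\in\Dom$ are stored, then in $O(\log n)$ rounds we can store a point
$z''\approx\Prox(z,g(z'))$.
\end{lemma}

\begin{proof}
We must minimize $\langle c,(f,y)\rangle+R(f,y)$ over $\Dom$, where
$c=\frac14g(z')-\nabla R(z)$. Both endpoints of an arc $a$ can compute $c_a$, and
each vertex $v$ can compute $c_v$. For fixed $y$, the unique best $f$ is given by
\[
F(y)_a=\exp\Big(-1-\frac{c_a+y_u^2+y_v^2}{24}\Big)\ \text{ clipped to }[f_{\min},h],
\qquad a=(u,v).
\]
For fixed $f$, let $d_v>0$ be the sum of $f_a$ over all arcs with endpoint $v$.
The unique best $y$ is given by
\[
Y(f)_v=-\frac{c_v}{2d_v}\ \text{ clipped to }[0,1]\quad(v\notin S),\qquad
Y(f)_v=0\quad(v\in S).
\]
A minimizer $(f,y)$ exists by compactness, and it satisfies $f=F(y)$ and
$y=Y(F(y))$.

Suppose that $y$ changes by at most $\epsilon$ in every coordinate. Then each
$\ln F(y)_a$ changes by at most $4\epsilon/24=\epsilon/6$, and so does each
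$\ln d_v$. The clipped value $Y(f)_v$ is a $1$-Lipschitz function of $\ln d_v$.
Thus $Y\circ F$ contracts the maximum norm by a factor of $6$. The minimizer is
therefore unique, and iterating $Y\circ F$ from $y=\mathbf 0$ converges to its
$y$-part.

One application of $Y\circ F$ only requires each vertex to tell its neighbors its
current value. We round the values to multiples of $2^{-O(\log n)}$, so that this
takes one round. After $j$ applications the error is at most $6^{-j}$ plus twice
the rounding unit. We take $j=O(\log n)$ and exchange the final values. Both
endpoints of each arc then compute $F(y)_a$, whose error is at most $h$ times the
error in $y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:flow}]
The iteration makes $2T=O(h\log n)$ calls to Lemma~\ref{le:prox}, and the
endpoints of each arc can form $\bar f_a$ locally. Lemma~\ref{le:correct} gives
the bound on $\Psi$.
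\end{proof}

\section{Multi-Message Broadcast}\label{se:broadcast}

We begin by relating $\OPT$ to the parameter $Q$ of the overview. We then show
that a random half of any vertex set can serve the other half, and finally
assemble the algorithm.

\begin{lemma}\label{le:lower}
$Q=O(\OPT)$ and $D\le2Q$.
\end{lemma}

\begin{proof}
Every vertex is within distance $Q$ of any fixed vertex that holds a token, so
$D\le2Q$.

Let $\beta$ be a constant such that an edge has at most $2^{\beta\kappa}$ possible
contents per round and direction, silence included. Fix a protocol with $T=\OPT$
rounds and a vertex $v$. Build a flow network with nodes $(u,t)$ for $u\in V$ and
$0\le t\le T$. A source is joined to $(u,0)$ with capacity $k_u$. There are
\emph{memory arcs} $(u,t)\to(u,t+1)$ of infinite capacity, and \emph{message arcs}
$(u,t)\to(u',t+1)$ of capacity $2\beta$ for all neighbors $u,u'$. The sink is
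$(v,T)$.

Consider a cut of finite capacity, with sink side $Z$. Suppose that $c$ message
arcs enter $Z$, and that the vertices $u$ with $(u,0)\notin Z$ hold $x$ tokens in
total. The capacity of the cut is $k-x+2\beta c$. By averaging, we can fix the
random bits and the other $k-x$ tokens so that the protocol succeeds on at least
$2/3$ of the $2^{x\kappa}$ values of these $x$ tokens. No memory arc enters $Z$.
By induction on $t$, the state of $u$ after round $t$ is determined by the
contents of the $c$ arcs whenever $(u,t)\in Z$. This applies to the output of $v$,
so $2^{\beta\kappa c}\ge\frac23\cdot2^{x\kappa}$. Since we may assume
$\kappa\ge2$, it follows that $2\beta c\ge x$.

Every cut thus has capacity at least $k$, and there is a flow of value $k$. Its
paths project to a routing in $G$ that sends $k_u$ units from each $u$ to $v$,
along walks of at most $T$ edges and with loads at most $4\beta T$.
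\end{proof}

\subsection{Serving Many Vertices at Once}

Suppose that each vertex, on its own, can reach $s$ with a routing of quality $h$.
Superimposing these routings for a set $X$ may multiply the loads by $|X|$. But
routings that overlap heavily also connect their owners to each other, and the
next lemma exploits this. Let $\Lambda=\Theta(\log n)$ be a sufficiently large
integer.

\begin{lemma}\label{le:halving}
Let $H$ be a graph on $V$ and let $s\in V$. Suppose that for each $v\in V$ some
routing in $H$ of quality $h$ sends $k$ units from $v$ to $s$. Fix $X\subseteq V$,
and let $X'$ contain each vertex of $X$ independently with probability $1/2$. Then
w.h.p.\ there is a single routing in $H$ of quality $8\Lambda h$ that sends $k$
units from every $v\in X$ to $X'\cup\{s\}$.
\end{lemma}

\begin{proof}
Erase loops and divide the weights by $k$. For each $v$ this gives a distribution
$\mathcal P_v$ on simple paths from $v$ to $s$ with at most $h$ edges, under which
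every edge is used with probability at most $\eta=h/k$.

Call a simple path \emph{short} if it has at most $2h$ edges. A path with no edges
is allowed. A \emph{plan} gives each $v\in X$ either one short path to $s$, of
weight $1$, or short paths to $\Lambda$ distinct vertices of $X$, of weight
$1/\Lambda$ each. We claim that some convex combination of plans has all loads at
most $2\Lambda\eta$. There are finitely many plans. By the minimax theorem, it is
enough to show that for all edge lengths $\ell_e\ge0$ with $\sum_e\ell_e=1$, some
plan has total weighted length at most $2\Lambda\eta$.

For $v\in X$, let $r_v$ be the least $r$ such that short paths of length at most
$r$ lead from $v$ either to $s$ or to $\Lambda$ distinct vertices of $X$. There is
a plan of total weighted length at most $\sum_vr_v$. Every path in the support of
$\mathcal P_v$ has length at least $r_v$.

View each edge $e$ as a segment of length $\ell_e$. Say that $v\in X$
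\emph{claims} an interior point of an edge if some path in the support of
$\mathcal P_v$ reaches that point after traveling a distance less than $r_v/2$.
Suppose that a point is claimed by $\Lambda$ vertices, and let $v$ be one of them
with the largest $r_v$. For any other such vertex $u$, joining the two initial
pieces gives a walk from $v$ to $u$ with at most $2h$ edges and of length less
than $(r_v+r_u)/2\le r_v$. Also $v$ reaches itself at length $0<r_v$. This
contradicts the choice of $r_v$, so each point is claimed by fewer than $\Lambda$
vertices.

The initial piece of length $r_v/2$ of a random path from $\mathcal P_v$ consists,
up to finitely many points, of points claimed by $v$. Each point lies on this path
with probability at most $\eta$. So $r_v/2$ is at most $\eta$ times the total
length of the set claimed by $v$. Summing over $v$ gives
$\sum_vr_v/2\le\Lambda\eta\sum_e\ell_e=\Lambda\eta$, which proves the claim.

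Fix such a convex combination. It does not depend on $X'$. It sends one unit out
of each $v\in X$, and at most $1/\Lambda$ of that unit ends at any one vertex
other than $s$. The amount ending in $X'\cup\{s\}$ has expectation at least $1/2$.
By Hoeffding's inequality it is at least $1/4$, except with probability
$e^{-\Lambda/8}$. W.h.p.\ this holds for all $v\in X$. Keep only the paths that
end in $X'\cup\{s\}$, and rescale those of each $v$ to total weight $k$. Weights
grow by a factor of at most $4k$, so all loads are at most
$8\Lambda\eta k=8\Lambda h$.
\end{proof}

\subsection{Broadcast in General Graphs}

\begin{theorem}\label{th:broadcast}
In the \CONGEST model, Broadcast can be solved, w.h.p., in
$O(\OPT\cdot\log^8n)$ rounds and with $\tO(m+nk)$ messages. All vertices also
learn a number $h$ with $h=O(\OPT)$ and $\OPT=\tO(h)$.
\end{theorem}

\begin{proof}
Elect a leader $s$ and build a BFS tree rooted at it. W.h.p.\ this takes $O(D)$
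rounds and $O(m\log n)$ messages~\cite{KPPRT15}. Use the tree to tell everyone $k$
and the depth $h_0$ of the tree. Label each token with its owner and its position
in the owner's list.

We try the guesses $h=h_0,2h_0,4h_0,\dots$ in turn. If $k\le h$, we pipeline all
tokens up and then down the tree and stop, which takes $O(h)$ rounds and $O(nk)$
messages. Otherwise we perform the following steps.
\begin{description}
\item[Step 1.] Apply Theorem~\ref{th:sparsify} with $W=\lceil k/h\rceil$ to obtain
$H$.
\item[Step 2.] Apply Theorem~\ref{th:route} on $H$ with $S=\{s\}$ and quality
$\gamma h$. The packets are the labeled tokens. The leader removes duplicates and
numbers the tokens that it has received.
\item[Step 3.] Let $X_0=V$. For $i<I=\Theta(\log n)$, let each vertex of $X_i$
join $X_{i+1}$ independently with probability $1/2$. For $i=I-1,\dots,0$, apply
Theorem~\ref{th:route} on $H$ with $S=X_{i+1}\cup\{s\}$ and quality
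$16\Lambda\gamma h$. Each vertex of $X_i\setminus S$ issues $k$ packets numbered
$1,\dots,k$. The reply to packet $j$ is the $j$th labeled token, if the answering
vertex has it.
\item[Step 4.] Check over the BFS tree whether every vertex has $k$ distinct
labeled tokens. If so, stop. Otherwise go on to the next guess.
\end{description}

\paragraph{Correctness.}
The algorithm stops only when the broadcast is complete. We show that w.h.p.\ it
stops at the first guess $h\ge Q$, if not earlier. For each $v$ there is then a
routing $R_v$ in $G$ of quality $h$ that sends $k_u$ units from every $u$ to $v$.
Its total weight is $k\le Wh$, so by Theorem~\ref{th:sparsify}(b) we may take
$R_v$ to be a routing in $H$ of quality $\gamma h$. The routing $R_s$ shows that
the instance of Step 2 is feasible. Hence $s$ learns all tokens.

Reverse the walks of $R_v$ and continue them with the walks of $R_s$, matching up
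the $k_u$ units at each vertex $u$. This sends $k$ units from $v$ to $s$ with
quality $2\gamma h$. Apply Lemma~\ref{le:halving} to $X=X_i$ and $X'=X_{i+1}$,
conditioned on $H$ and $X_i$. W.h.p.\ all $I$ instances of Step 3 are feasible.
W.h.p.\ $X_I$ is empty, so all vertices of $X_I\cup\{s\}$ know all tokens when
Step 3 begins. By Theorem~\ref{th:route} and downward induction on $i$, the same
becomes true of $X_i\cup\{s\}$ for every $i$, and $X_0=V$.

\paragraph{Round Complexity.}
For one guess, Step 3 dominates. It takes
$I\cdot O(\Lambda\gamma h\log^3n)=O(h\log^8n)$ rounds. We have $h_0\le D\le2Q$, so
w.h.p.\ the last guess is at most $2Q$. The guesses grow geometrically, and the
total is $O(Q\log^8n)=O(\OPT\cdot\log^8n)$ by Lemma~\ref{le:lower}.

The last guess $h$ is the promised estimate. We have just seen that $h=O(\OPT)$.
The movement of the tokens never depends on their contents, so any successful
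execution, with its random bits fixed, is a protocol for this instance with
$\tO(h)$ rounds. Hence $\OPT=\tO(h)$.

\paragraph{Message Complexity.}
There are $O(\log n)$ guesses, since we stop once $h\ge k$. For one guess, Steps 1
and 4 send $\tO(m)$ messages. Steps 2 and 3 last $\tO(h)$ rounds and use only the
edges of $H$. They are run only when $k>h$, so that $Wh\le2k$. By
Theorem~\ref{th:sparsify}(a), which holds whether or not the guess is right, they
send
\[
\tO(h)\cdot O(nW\log^3n)=\tO(nk)
\]
messages.
\end{proof}

\subsection{Aggregation}

Define $\OPT_{\mathrm{agg}}$ like $\OPT$, as the least number of rounds in which a
protocol designed for the given $G$ and $k$ solves Aggregation.

\begin{cor}\label{cor:aggregate}
In the \CONGEST model, Aggregation can be solved, w.h.p., in
$\tO(\OPT_{\mathrm{agg}})$ rounds and with $\tO(m+nk)$ messages.
\end{cor}

\begin{proof}
If all vectors except that of one vertex $s$ are zero, an Aggregation protocol
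broadcasts $k$ tokens from $s$. So for every $s$, this Broadcast instance has
$\OPT\le\OPT_{\mathrm{agg}}$.

Elect a leader $s$ and run Theorem~\ref{th:broadcast} on $k$ dummy tokens held by
$s$. For each $j$, every other vertex records the round in which it first saw
token $j$, whether as a recipient or as a relay, and the neighbor that sent it. A
vertex sees a token before it forwards it, so these records form a spanning tree
rooted at $s$ for each $j$.

Replay the recorded transmissions backwards in time. In place of token $j$, a
vertex sends its parent the sum of its own $j$th coordinate and the values that it
has received from its children in tree $j$. The children have already transmitted,
and no edge carries more than it did originally. At the end $s$ knows the sum. It
distributes the sum by replaying the same transmissions forwards. Each replay
takes no longer than the broadcast and sends $O(nk)$ messages.
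\end{proof}

\section{Conclusion}\label{se:conclusion}

We have seen that a network of unknown topology can broadcast $k$ tokens almost as
fast as the best protocol designed for it, while sending about as many messages as
the textbook algorithm. Two questions remain. The first is how small the overhead
can be made. We have not tried to optimize the factor $\log^8 n$, and we do not
know whether it can be lowered to $O(\log n)$.

The second concerns randomness. The flow computation of Lemma~\ref{le:flow} is
deterministic, but the sparsification, the packet walks, and the sets $X_i$ are
not. We expect that this can be avoided.

\begin{conj}
There is a deterministic \CONGEST algorithm that solves Broadcast on every network
in $\tO(\OPT)$ rounds and with $\tO(m+nk)$ messages.
\end{conj}

\end{document}
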